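# Typical periodic optimization on the full shift: the exact regularity condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quas and Siefken proved that periodic maximizing measures are typical among functions with variations $O(A_n)$ when $A_{n+1}/A_n\to0$. Contreras proved the same for $A_n=\theta^n$. We determine all sequences $A$ for which this conclusion holds. In particular, it holds whenever $A_n$ decays faster than every power of $n$, and it fails for every power.

## 1. Introduction

Let $T$ be the shift on $\Omega=\mathcal A^{\mathbb N}$, where $\mathcal A\supseteq\{0,1\}$ is finite. Let $A=(A_n)_{n\ge0}$ be positive and non-increasing, with limit $0$. Put $d(x,y)=A_n$ if $x,y$ first differ at index $n$. Let $C_A$ be the space of $d$-Lipschitz functions, with Lipschitz constant $|f|$ and norm $|f|+\|f\|_\infty$.

An invariant probability measure $\nu$ is *maximizing* for $f$ if it maximizes $\nu(f)=\int f\,d\nu$. For a periodic orbit $O$ with invariant measure $\mu_O$, let $P_O$ be the set of $f\in C_A$ whose only maximizing measure is $\mu_O$. We say that $C_A$ has *typical periodic optimization* (TPO) if the union of the interiors of the sets $P_O$ is dense.

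**Previous results.**

- Quas and Siefken [QS] proved TPO when $A_{n+1}/A_n\to0$.
- Contreras [C] proved TPO when $A_n=\theta^n$, and more generally for Lipschitz functions over expanding maps, as conjectured by Yuan and Hunt [YH]. This was extended to other systems in [HLMXZ, HJXZ].
- Jiang, Li and Sun [JLS], working with polynomially decaying moduli, found a summable $A$ for which TPO fails. In their example an open set of functions is maximized on the Fibonacci subshift.

The probabilistic analogue of TPO is treated in [BZ, DLZ, HKL], for exponential or faster decay. Bousch's theorem [B] concerns the Walters space, which has a different norm. To my knowledge, TPO was not known in $C_A$ for any subexponential $A$.

**New results.** Put $V_n=\sum_{j\ge n}A_j$.

**Theorem A.** *The following are equivalent.*

1. *$C_A$ has TPO.*
2. *The functions having a periodic maximizing measure are dense in $C_A$.*
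3. *$V_0<\infty$ and*
$$\inf_{1\le L\le m}\Big(\frac{V_{m+L}}{V_m}+\frac{mA_m}{V_L}\Big)=0.\tag{$*$}$$

**Theorem B.** *There is a uniquely ergodic subshift $K$ without periodic points with the following property. Whenever $\inf_n A_{2n}/A_n>0$, the invariant measure of $K$ is the only maximizing measure of every function near $-d(\cdot,K)$ in $C_A$.*

**Corollary C.**

1. *If $A_n=O(n^{-k})$ for every $k$, then $C_A$ has TPO.*
2. *If $\lim A_{2n}/A_n$ exists, then $C_A$ has TPO if and only if the limit is $0$.*
3. *For every summable non-increasing sequence $B$ there is $A\ge B$ such that $C_A$ has TPO.*

Part 1 contains the theorem of [QS] and the full-shift case of [C]. It also covers $A_n=e^{-n^\beta}$ and $A_n=e^{-(\log(n+1))^{1+\beta}}$ for all $\beta>0$. Part 3 shows that $(*)$ cannot be replaced by a bound on the rate of decay.

**Borrowed ideas.** Closing a minimal recurrence and perturbing by the distance to the resulting orbit come from [YH, QS, C]. Repeated splitting of a periodic orbit comes from [HLMXZ], where the period is halved at each step. We perturb first, and then halve the number of departures from a reference orbit. The number of splittings then depends only on the size of the perturbation, so no exponential decay is needed. Theorem B uses the same kind of potential as [JLS], with a different subshift.

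Section 3 proves (3)⇒(1), Sections 4 and 6 prove (2)⇒(3), and (1)⇒(2) is trivial.

## 2. Preliminaries

Write $S_nf=\sum_{i<n}f\circ T^i$, and let $\operatorname{var}_nf$ be the largest oscillation of $f$ on a cylinder of length $n$. Put $\gamma_j=A_{j-1}-A_j$, so that
$$A_n=\sum_{j>n}\gamma_j,\qquad V_n=\sum_{j>n}(j-n)\gamma_j .$$
A *$j$-function* is a function of the first $j$ symbols.

**Lemma 1.** *We have $|h|\le\varepsilon$ if and only if $h=\mathrm{const}+\sum_{j\ge1}\gamma_jh_j$, where each layer $h_j$ is a $j$-function with values in $[0,\varepsilon]$.*

*Proof.* Sufficiency is clear. For necessity, choose inductively nested closed intervals $I_w\supseteq h([w])$ of length $\varepsilon A_{|w|}$, one for each word $w$. Let $\gamma_jh_j(x)$ be the increase of the left endpoint between the prefixes of $x$ of lengths $j-1$ and $j$. ∎

For a subshift $Y$ put $d_Y=d(\cdot,Y)$, so $|d_Y|\le1$. Let $u_j=u_j(Y,\nu)$ be the $\nu$-probability that the first $j$ symbols do not form a word of $Y$. Then $\nu(d_Y)=\sum_j\gamma_ju_j$.

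For an invariant measure $\nu$ and a set $B$, the *window function* is $\omega(n)=\nu(\bigcup_{i<n}T^{-i}B)$. Its increments $\nu(B\setminus\bigcup_{1\le i\le n}T^{-i}B)$ are non-increasing. Hence
$$\omega(n)\text{ is non-decreasing and }\omega(n)/n\text{ is non-increasing.}\tag{1}$$
The same holds for the proportion of windows of length $n$ in a cyclic word that contain one of a given set of marked places.

The next lemma is known; see [YH, BZ2].

**Lemma 2.** *If $\mu_O$ is maximizing for $g$ and $\delta>0$, then $g-\delta d_O$ lies in the interior of $P_O$.*

*Proof.* Let $p$ be the period. If $x$ shares its first $2p$ symbols with $y\in O$, then $T^iy$ is a nearest point of $O$ to $T^ix$ for $i<p$. Thus $|S_ph(x)/p-\mu_O(h)|\le|h|\,S_pd_O(x)/p$. For any other $x$, the left side is at most $|h|A_0d_O(x)/A_{2p}$. Integrating gives
$$|\nu(h)-\mu_O(h)|\le(1+A_0/A_{2p})\,|h|\,\nu(d_O)$$
for every invariant $\nu$. The lemma follows. ∎

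## 3. Sufficiency of $(*)$

Assume $V_0<\infty$. For $g\in C_A$ let $\beta=\max_\nu\nu(g)$. As in the Mañé–Conze–Guivarc'h lemma, put
$$v(x)=\sup\{S_n(g-\beta)(y):n\ge0,\ T^ny=x\},\qquad G=\beta-g+v\circ T-v\ge0 .$$
Comparison with periodic points gives $v\le|g|V_1$, and clearly $\operatorname{var}_kv\le|g|V_{k+1}$. So $G$ is continuous and vanishes on the support of every maximizing measure. Moreover
$$|S_pG(x)-S_pG(y)|\le2|g|V_{k+1}\quad\text{if $x,y$ share their first $p+k$ symbols.}\tag{2}$$

The *deficit* of a word $w$ is $D_g(w)=S_{|w|}G(w^\infty)$. Suppose $x$ and $T^px$ share their first $k$ symbols, and let $w=x_0\cdots x_{p-1}$. Then $w^\infty$ and $x$ share their first $p+k$ symbols, so
$$D_g(w)\le S_pG(x)+2|g|V_{k+1}.\tag{3}$$
Call $w$ *$k$-separated* if the $|w|$ shifts of $w^\infty$ have distinct prefixes of length $k$.

**Lemma 3.** *Let $w$ be $k$-separated, with length $p$, orbit $O$ and deficit $D=D_g(w)$. Let $s>k$.*

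*(a) For every invariant $\nu$, we have $u_s(O,\nu)\le\dfrac{s-k}{V_k-V_s}\,\nu(d_O)$.*

*(b) If $D\big(1+\frac{s-k}p\big)+2|g|V_s\le\varepsilon(V_k-V_s)$, then $\mu_O$ is maximizing for $g-\varepsilon d_O$.*

*Proof.* By separation, a word of length greater than $k$ is a word of $O$ exactly when all its subwords of length $k+1$ are. Thus $t\mapsto u_{k+t}$ is a window function, and (1) gives $u_{k+t}\ge u_s\min(t,s-k)/(s-k)$. Multiplying by $\gamma_{k+t}$ and summing over $t\ge1$ proves (a).

For (b), take a typical point $x$ of an ergodic measure $\nu\ne\mu_O$. Call a time $i$ good if the first $s$ symbols of $T^ix$ form a word of $O$. Bad times have frequency $u_s>0$. Apart from an initial interval, they come in intervals of length at least $s-k$. So maximal good intervals have frequency at most $u_s/(s-k)$.

Along a good interval of length $n$, the point $x$ agrees with a point of $O$ for $n+s-1$ symbols. By (2), the sum of $G$ over the interval is at least $nD/p-D-2|g|V_s$. Since $G\ge0$ at bad times,
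$$\nu(g)-\mu_O(g)=\frac Dp-\nu(G)\le\frac{u_s}{s-k}\Big(D\Big(1+\frac{s-k}p\Big)+2|g|V_s\Big)\le\varepsilon\,\nu(d_O).\qquad∎$$

Now assume $(*)$. Fix $f$ with $|f|\le1$ and fix $0<\varepsilon<1$. Scaling and adding constants do not affect maximizing measures. By Lemma 2, it therefore suffices to find a function $f'$ with $|f'-f|\le2\varepsilon$ that has a periodic maximizing measure.

Suppose there is none. By Lemma 3(b), if $|g-f|\le\varepsilon$, $w$ is $k$-separated and $s>k$, then
$$\varepsilon V_k<D_g(w)\Big(1+\frac{s-k}{|w|}\Big)+5V_s.\tag{4}$$

**Choice of scales.** Put
$$C=\lceil32/\varepsilon\rceil,\qquad J=\lceil\log_2(16/\varepsilon)\rceil,\qquad\delta=\frac\varepsilon{100}\Big(\frac\varepsilon{21}\Big)^J.$$
There are $m_0,L\ge1$ such that, with $Q=CL$ and $s=m_0+L$,
$$Q\le m_0,\qquad V_s\le\delta V_{m_0},\qquad m_0A_{m_0}\le\delta V_Q.$$
To see this, take pairs $(m_i,L_i)$ along which both quotients in $(*)$ tend to $0$. If $L_i=L$ along a subsequence, then $m_i\to\infty$ along it, and a large $m_0=m_i$ works.

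Otherwise $L_i\to\infty$. Put $L=\lfloor L_i/C\rfloor$ and cover $[m_i,m_i+L_i]$ by at most $2C$ consecutive intervals of length $L$. The left endpoint $m_0\le2m_i$ of one of them satisfies $V_{m_0+L}/V_{m_0}\le(V_{m_i+L_i}/V_{m_i})^{1/(2C)}$. Also $m_0A_{m_0}/V_Q\le2m_iA_{m_i}/V_{L_i}$. So a large $i$ works.

Let $m$ be the largest index with $V_m>V_{m_0}/2$. Let $n=m+\ell$ be the least index with $V_n\le V_m/2$. Then $m_0\le m<n\le s$, and
$$(m+1-m_0)A_{m_0}\ge V_{m_0}/2,\qquad\ell A_{m_0}\ge V_m/2,\qquad V_s\le2\delta V_m.$$

**Step 1: there are no short returns.** Let $|g-f|\le\varepsilon$.

(i) *If $|w|\le Q$, then $D_g(w)>8A_{m_0}|w|$.*

We may assume that $w$ is primitive, hence $Q$-separated. If the inequality failed, (4) would give $\varepsilon V_Q<8sA_{m_0}+5V_s\le21\delta V_Q$, which is false.

(ii) *If $x$ lies in the support of a $g$-maximizing measure, and $x,T^px$ share their first $m$ symbols with $p\ge1$, then $p>Q$.*

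Put $w=x_0\cdots x_{p-1}$ and $c=\lceil(m+1-m_0)/p\rceil$. Then $p+m\ge cp+m_0$, so (2) gives $cD_g(w)\le4V_{m_0}\le8cpA_{m_0}$. Now apply (i).

**Step 2: a first perturbation.** In the support of an $f$-maximizing measure, choose $x$ and $p\ge1$ such that $x,T^px$ share their first $m$ symbols, with $p$ as small as possible. The word $x_0\cdots x_{p-1}$ is $m$-separated, has $f$-deficit at most $2V_m$, and has length $p>Q$. Let $O$ be its orbit.

Put $g=f-\varepsilon d_O$ and let $\nu$ be $g$-maximizing. Then $\varepsilon\nu(d_O)\le\nu(f)-\mu_O(f)\le2V_m/p$. Lemma 3(a) gives
$$u_n(O,\nu)\le\frac{4\ell}{\varepsilon p},\qquad u_s(O,\nu)\le\frac{4L}{\varepsilon p}\le\frac18.$$

Call a word *foreign* if it is not a word of $O$. By Markov's inequality there is $z\in\operatorname{supp}\nu$ such that, among its first $2p$ positions, fewer than $p$ start a foreign $s$-word and fewer than $16\ell/\varepsilon$ start a foreign $n$-word. Since $O$ has only $p$ words of length $s$, two of these $2p$ positions start the same $s$-word. Let $w_0$ be the word between them.

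Let $b(w)$ be the number of positions in one period of $w^\infty$ that start a foreign $n$-word, and put $E(w)=D_g(w)+V_s$. By (3),
$$b(w_0)<16\ell/\varepsilon,\qquad E(w_0)\le5V_s\le10\delta V_m.$$

**Step 3: splitting.** Call $w$ *admissible* if every $n$-word of $w^\infty$ occurs in $\operatorname{supp}\nu$ and $E(w)\le\varepsilon V_m/10$. The word $w_0$ is admissible.

An admissible word has length greater than $Q$. Indeed, $|w|\le\ell$ contradicts (ii), while $\ell<|w|\le Q$ gives $D_g(w)>4V_m$ by (i). Hence (4) yields
$$\varepsilon V_k\le5E(w)\quad\text{if $w$ is admissible and $k$-separated, with $k\ge m$.}\tag{5}$$
For $k\ge s$ this inequality is trivial and needs no separation. Since $V_{n-1}>V_m/2$, no admissible word is $(n-1)$-separated.

Let $w$ be admissible, and let $k\le s$ be maximal such that $w$ is not $k$-separated. Then $k\ge n-1$ and $\varepsilon V_{k+1}\le5E(w)$. After a rotation, $w=w'w''$, where $w',w''$ are non-empty and $(w'w'')^\infty,(w''w')^\infty$ share their first $k$ symbols. By (3) and $G\ge0$,
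$$E(w'),\,E(w'')\le E(w)+4V_{k+1}\le(21/\varepsilon)E(w).$$
Since $k\ge n-1$, the cyclic $n$-words of $w'$ and $w''$ together are those of $w$, with multiplicity. Thus $b(w')+b(w'')=b(w)$. Keep the part with the smaller value of $b$.

By the choice of $\delta$, we can do this $J$ times starting from $w_0$, and all words obtained are admissible. The final word $w$ has $b(w)<\ell\le|w|$. One foreign $(m+1)$-word in $w^\infty$ would force $b(w)\ge\ell$, so $w^\infty\in O$. The primitive root of $w$ is then admissible and $m$-separated, hence $(n-1)$-separated. This contradiction proves (3)⇒(1). ∎

## 4. The non-summable case

Assume $\sum A_n=\infty$. Put $k(j)=\lfloor\min(\sqrt j,1/A_{j-1})\rfloor$. Let $f_j$ be the indicator that the first $j$ symbols have no period in $[1,k(j)]$, and let $f=\sum\gamma_jf_j$. We show that $f+h$ has no periodic maximizing measure when $|h|\le1/2$.

Let $O$ have period $p$, and let $N$ be a large multiple of $p$. Changing one symbol in every $N$ gives a periodic measure $\nu_N$. The proportion of $j$-windows that change is $\min(j,N)/N$.

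Suppose that $p\le k(j)$, $2pk(j)\le j$ and $pk(j)<N$. Then $f_j=0$ on windows of $O$, and $f_j=1$ on changed windows. Indeed, a changed window with a period $k'\le k(j)$ would also have period $pk'$. This would equate a changed symbol with an unchanged one in the same residue class modulo $p$.

The other indices $j$ belong either to a finite set independent of $N$, or to $\{j:A_{j-1}\le p/N\}$. On the latter set $\sum\gamma_j\le p/N$. By Lemma 1,
$$N\,(\nu_N-\mu_O)(f+h)\ge\tfrac12\sum_j\gamma_j\min(j,N)-O(1)=\tfrac12\sum_{i<N}A_i-O(1).$$
This is positive for large $N$. ∎

## 5. Towers and Theorem B

Let $\Gamma\subset\{0,1\}^{\mathbb N}$ be the subshift forbidding $11$. We call its symbols *letters*. For $r\ge4$ define the substitution
$$\sigma_r(0)=0^{r-2}10,\qquad\sigma_r(1)=0^{r-1}1.$$
A *tower* is a finite sequence $\tau=(r_1,\dots,r_t)$ of such integers. Associate with it
$$\sigma_\tau=\sigma_{r_1}\circ\dots\circ\sigma_{r_t},\qquad q=r_1\cdots r_t,\qquad s=q(1-2/r_t),\qquad X_\tau=\bigcup_{i<q}T^i\sigma_\tau(\Gamma).$$
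The empty tower has $q=1$, $s=0$ and $X_\tau=\Gamma$. The two distinct words $\sigma_\tau(0),\sigma_\tau(1)$ are the *cells* of $\tau$. Write $Y_r=X_{(r)}\subset\Gamma$.

For a function $g$ on $\Omega$, put $g^\tau=S_qg\circ\sigma_\tau$. Each invariant measure $\nu$ on $\Gamma$ induces an invariant measure on $X_\tau$ that gives $g$ the integral $\nu(g^\tau)/q$. Every periodic measure on $X_\tau$ arises from a periodic $\nu$.

**Lemma 4.**

*(a) A word of $X_\tau$ of length at least $3q$ determines its cell boundaries. In particular, all periods in $X_\tau$ are multiples of $q$.*

*(b) Let $\theta$ be a $j$-function of oscillation at most $1$. Then $\theta^\tau$ depends on $\lceil j/q\rceil+1$ letters and has oscillation at most $\min(q,2(j-s)_+)$.*

*(c) Let $\phi$ be a function of $m\ge2$ letters. Define its lift $\tilde\phi$ on $X_\tau$ by applying $\phi$ to the letters spelled by the complete cells. Then $\tilde\phi$ depends on $(m+1)q$ symbols, and $\nu(\tilde\phi^\tau)=q\,\nu(\phi)$ for invariant $\nu$.*

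*Proof.* The empty tower is trivial. Let $\tau=(\tau',r)$, where $\tau'$ has cells $a,b$ of length $q'$.

(a) By induction the word determines its $\tau'$-cells. These spell a word of $Y_r$ of length at least $3r-1$, which contains two successive $1$s. Their distance is $r$, $r+1$ or $r-1$ according as they come from the letters $00$, $01$ or $10$. This locates the boundaries.

(b) Only the bound $2(j-s)_+$ needs proof. If two points of $\Gamma$ have the same first letter, their images share $q+s$ symbols, and the bound follows.

Otherwise the images are $x=a^{r-2}ba^{r-1}\cdots$ and $x'=a^{r-1}ba^{r-2}\cdots$. Pair $T^ix$ with $T^{i+q'}x'$ for $i<q-q'$, and pair $T^{q-q'+i}x$ with $T^ix'$ for $i<q'$. In each of these two families, read backwards, the pairs share at least $s+1,s+2,\dots$ symbols. So $\theta$ differs on at most $2(j-s)_+$ pairs.

(c) This follows from (a) and $\tilde\phi^\tau=\phi+(q-1)\,\phi\circ T$. ∎

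**Proof of Theorem B.** Let $K$ be the intersection of the nested subshifts $X_{(4,\dots,4)}$. It has no periodic points, by Lemma 4(a).

Let $\theta$ be a $j$-function with values in $[0,1]$, and choose $\tau=(4,\dots,4)$ with $2j\le q<8j$. As $s=q/2\ge j$, the function $\theta^\tau$ is a constant $qc$.

If the first $3q$ symbols of $x$ form a word of $K$, let $i\in[0,q)$ be its first cell boundary and put $v(x)=S_i(\theta-c)(x)$. Otherwise put $v(x)=0$. The function $S_q(\theta-c)-v+v\circ T^q$ is bounded by $3q$, and it vanishes when the first $4q$ symbols form a word of $K$. So for every invariant $\nu$,
$$|\nu(\theta)-c|\le3u_{32j}(K,\nu).$$
In particular $K$ has a unique invariant measure $\mu$, and $c=\mu(\theta)$.

Let $n(x)$ be the length of the longest prefix of $x$ that is a word of $K$, and put $A_\infty=0$. Lemma 1 and the hypothesis on $A$ give
$$|\nu(h)-\mu(h)|\le3|h|\sum_j\gamma_ju_{32j}=3|h|\int A_{\lfloor n(x)/32\rfloor}\,d\nu\le C|h|\,\nu(d_K),$$
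with $C$ depending only on $A$. Hence $\mu$ is the only maximizing measure of $-d_K+h$ when $|h|<1/C$. ∎

## 6. Necessity of $(*)$

Assume that $V_0<\infty$ and that $(*)$ fails. Then there is $M\ge2$ such that, for $1\le L\le m$,
$$V_{m+L}\le V_m/M\quad\Longrightarrow\quad V_L\le MmA_m.\tag{6}$$
We construct $f$ such that a periodic maximizing orbit of any nearby function would lie in towers of every height.

Fix $R=1000$, $\Lambda=R^4$ and $\zeta=1/100$. We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $A$. Put
$$U_n=\sum_{j>n}j\gamma_j=V_n+nA_n.$$
This sequence is non-increasing, tends to $0$, and satisfies $U_{2n}\le2V_n$.

### 6.1 Scales

**Lemma 5.** *There are powers $R\le n_0<n_1<\cdots$ of $R$ with $\Lambda U_{n_{t+1}}\le U_{Rn_t}$, such that each $t$ is of one of two types.*

- *Gentle: $U_{n_t}\lesssim U_{n_{t+1}}$.*
- *Steep: there are integers $N,\ell$ with $RN\le n_{t+1}\le R^2N$ and $n_t/R^3\le\ell\le N/R^6$, such that*
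$$A_j\lesssim A_N\ \ (j\ge N/4),\qquad U_{n_t}\lesssim NA_N,\qquad V_N\le\ell A_N\lesssim U_{n_{t+1}}.$$

*Proof.* Fix $D$ large in terms of $M$. Call $m$ a *cliff* if $V_{m+L}\le V_m/M$ for some $1\le L\le m/D$. Put $\ell(m)=\lceil MV_m/A_m\rceil$. Every cliff $m$ has the following properties.

(a) $V_m\le2LA_m\le2mA_m/D$. Hence $\ell(m)\le m/R^6$.

(b) $A_j\le8MA_m$ for $j\ge m/4$, because $mA_j/8\le V_L\le MmA_m$.

(c) $V_{\ell(m)}\le8M^2mA_m$. Indeed $V_{m-\ell(m)}\ge\ell(m)A_m\ge MV_m$, so (6) and (b) apply.

(d) Every cliff $m'\ge2m$ has $\ell(m')\ge m/2$. Indeed $m'A_{m'}\le2V_m\le4mA_m/D$, so (c) gives $V_{\ell(m')}<mA_m/2\le V_{\lfloor m/2\rfloor}$.

There is also a constant $C_1$ with the following property.

(e) If $n$ is large and $(n,R^2n]$ contains no cliff, then $V_n\le C_1V_{R^2n}$.

To see this, note that $V_{n+1}\ge V_n/M$ for large $n$, by (6) and $nA_n\to0$. From $n+1$ we reach $R^2n$ in boundedly many steps $m\mapsto m+\lfloor m/D\rfloor$. Each step loses a factor of at most $M$.

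We choose large $n_t$ inductively so that
$$\text{every cliff }m\ge n_t/2\text{ has }\ell(m)\ge n_t/R^3.\tag{7}$$
Such cliffs satisfy $m\ge R^3n_t$ by (a), so (e) gives $U_{n_t}\le2C_1U_{Rn_t}$.

Given a cliff $m$, let $N$ be the last cliff in $[m,2m)$, and let $n(m)$ be the least power of $R$ that is at least $RN$. By (a) and (d), the number $n(m)$ satisfies (7), and $(N,R^2N]$ contains no cliff. Start with $n_0=n(m)$ for a large cliff $m$. If there are only finitely many cliffs, start with any large power of $R$.

Put $\delta=1/(32M^2C_1\Lambda)$. Suppose some cliff $m\ge n_t/2$ has $mA_m\ge\delta U_{n_t}$. Take $n_{t+1}=n(m)$ and $\ell=\ell(N)$. The steep inequalities follow from (7) and from (a), (b), (e) at $N$. Also $U_{n_{t+1}}\le2V_N\le4NA_N/D\le U_{Rn_t}/\Lambda$.

Otherwise, let $n_{t+1}$ be the least power of $R$ with $U_{n_{t+1}}\le U_{Rn_t}/\Lambda$. By (c), every cliff $m\ge n_t/2$ satisfies
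$$U_{2\ell(m)}\le16M^2\delta U_{n_t}\le U_{Rn_t}/\Lambda,$$
so $n_{t+1}\le2R\,\ell(m)$. This gives (7) for $t+1$, and shows that $[n_t/2,R^2n_{t+1}]$ contains no cliff. By (e) and minimality, $U_{n_{t+1}}\gtrsim U_{n_{t+1}/R}>U_{Rn_t}/\Lambda\gtrsim U_{n_t}$. ∎

### 6.2 The inductive scheme

We choose first $\eta>0$ and then $\varepsilon\ll\eta$ sufficiently small, depending only on $A$.

We construct finite sets $\mathcal T_t$ of towers of height $t$, starting from the empty tower. The set $\mathcal T_{t+1}$ consists of *children* $(\tau,r)$ of the towers $\tau\in\mathcal T_t$. The values of $r$ for different children of one tower differ by more than $2$. By the proof of Lemma 4(a), a word of $X_\tau$ of length at least $3q$ then occurs in no other $X_{\tau'}$ with $\tau'\in\mathcal T_t$.

Each $\tau\in\mathcal T_t$ carries an integer $e\ge10q$ and functions $\phi_j$ on $\Gamma$, for $e<j\le n_{t+2}$, whose lifts are $j$-functions. Any $\phi_j$ not specified below is $0$. Define $f_t=\sum_j\gamma_jf_{t,j}$, where $f_{t,j}=\tilde\phi_j$ on the $j$-words of each $X_\tau$ with $e<j$, and $f_{t,j}=0$ on all other words. Also put
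$$f_{-1}=-\eta\,1_{\{x_0=1\}}-C_0\,1_{\{x_0\notin\{0,1\}\text{ or }x_0x_1=11\}},\qquad f=\sum_{t\ge-1}f_t,$$
where $C_0$ is chosen below.

Write $\rho(\nu)$ for the frequency of $1$s. Every $\tau\in\mathcal T_t$ will have the following properties.

**(I1)** $q\le n_t/R$, $\ 10q\le e\le n_t$, $\ e\lesssim q$, and $V_s\lesssim U_{n_t}$. If $t\ge1$, then $e\ge n_{t-1}$.

**(I2)** For invariant $\nu$ on $\Gamma$ we have $\nu\big((\sum_{i<t}f_i)^\tau\big)=\mathrm{const}-\pi\rho(\nu)$, where the number $\pi$ satisfies
$$\eta\sum_{s<j\le e}(j-s)\gamma_j\lesssim\pi\lesssim\eta U_{n_t}.$$

**(I3)** $\|\phi_j\|_\infty$ is at most $2\eta$ for $j\le n_t$, at most $2\zeta$ for $j\le n_{t+1}$, and at most $1$ always.

The empty tower satisfies (I1) and (I2) with $e=10$ and $\pi=\eta$. For children, the constants in (I1) and (I2) will come from Lemma 5 alone, so they do not grow with $t$.

By (I1), (I3) and Lemma 1, $f\in C_A$. Let $|h|\le\varepsilon$ and fix $t$. The remainder
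$$h+\sum_{i>t}f_i=\mathrm{const}+\sum_j\gamma_jg_j$$
has layers satisfying
$$\|g_j\|_\infty\le3\eta\ \ (j\le n_{t+1}),\qquad\|g_j\|_\infty\le3\zeta\ \ (j\le n_{t+2}),\qquad\|g_j\|_\infty\le2\ \ (\text{all }j).\tag{8}$$
Moreover $g_j=h_j$ if $j$ is at most the least value of $e$ in $\mathcal T_{t+1}$.

**Claim.** *Let $\tau\in\mathcal T_t$. Let $\nu$ be a periodic measure on $\Gamma$ that is not carried by $Y_r$ for any child $(\tau,r)$. Then some invariant $\nu'$ on $\Gamma$ has $\nu'((f+h)^\tau)>\nu((f+h)^\tau)$.*

The Claim finishes the proof of Theorem A. Changing one symbol of a cyclic word to $0$ changes the period sum of a function $g$ by at most $|g|V_0$. So for large $C_0$, any periodic maximizing orbit of $f+h$ lies in $\Gamma$. By the Claim and induction, for every $t$ it lies in $X_\tau$ for some $\tau\in\mathcal T_t$. Its period is then at least $4^t$ for every $t$, which is impossible.

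### 6.3 Estimates common to both types

Fix $\tau\in\mathcal T_t$, and regard $\nu$ as a cyclic word. Let $\Delta_n$ be the total variation distance between the distributions of $n$ consecutive letters under $\nu$ and $\nu'$. The *gain* in passing from $\nu$ to $\nu'$ is
$$\pi(\rho(\nu)-\rho(\nu'))+q\sum_j\gamma_j(\nu'(\phi_j)-\nu(\phi_j)).$$
The *cost* of layer $j$ is $\gamma_j|\nu'(g_j^\tau)-\nu(g_j^\tau)|$. By Lemma 4(b), it is at most
$$2\|g_j\|_\infty\,\gamma_j\min(q,2(j-s)_+)\,\Delta_{\lceil j/q\rceil+1}.\tag{9}$$
To prove the Claim we show that the gain exceeds the total cost.

Considering $j\le2q$ and $j>2q$ separately gives
$$\min(q,2(j-s)_+)\,(\lceil j/q\rceil+1)\le6(j-s)_+.\tag{10}$$
Put $m_j=\lfloor j/(2q)\rfloor$. For $j\ge e$ we have $\lceil j/q\rceil+1\le3m_j$, and functions of $m_j$ letters lift to $j$-functions. Also $q\sum_{j>e}\gamma_jm_j\le V_s$.

**Short layers.** Let $c_n(y)=\min(2,y_0+\dots+y_{n-1})$. Suppose we erase some $1$s of $\nu$, replacing them by $0$s, and obtain $\nu^*$ whose $1$s are at least $r_*$ apart. Let $\omega_*$ be the window function of the erased places. Then
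$$\rho(\nu)-\rho(\nu^*)=\omega_*(1),\qquad\nu(c_n)-n\rho(\nu^*)\ge\omega_*(n)\quad(n\le r_*).\tag{11}$$
In both types we set $\phi_j=-\eta c_{m_j}$ on an initial range $e<j\le j_0$. Put
$$G_*=\pi\omega_*(1)+\eta q\sum_{e<j\le j_0}\gamma_j\omega_*(m_j).$$
Erasure changes a proportion $\omega_*(n)$ of the $n$-windows. So by (1), (9), (I1) and (I2), the layers $j\le j_0$ of $h$ cost $\lesssim(\varepsilon/\eta)G_*$ in passing from $\nu$ to $\nu^*$. This is at most $G_*$.

**Long layers.** In both types we specify a subshift $Z\subset\Gamma$. Let $\chi_n$ indicate that the first $n$ letters do not form a word of $Z$. We set
$$\phi_j=-\chi_{m_j}\qquad(n_{t+1}<j\le n_{t+2}).$$
Let $\bar r$ be the largest $r$ among the children of $\tau$. Suppose that $\nu'$ is carried by $Z$, and that $\nu$ has a non-empty set of marked places whose window function $\omega$ satisfies:

**(L)** $\Delta_n\le\omega(n)$ for all $n$, and the word extending $5\bar r$ letters to each side of a marked place is never a word of $Z$.

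Then *on the layers $j>n_{t+1}$ the gain strictly exceeds the cost.* Indeed, these layers have $m_j\ge20\bar r$, so $\nu(\chi_{m_j})\ge\omega(m_j-10\bar r)\ge\omega(m_j)/2$. Put
$$W=\sum_{n_{t+1}<j\le n_{t+2}}\gamma_j\omega(m_j)>0,\qquad W'=\sum_{j>n_{t+2}}\gamma_j\omega(m_j).$$
The gain is at least $qW/2$. By (8) and (9), the cost is at most $18\zeta qW+12qW'$. Finally $W'\le2W/(\Lambda-1)$, by (1), the bounds $j/(4q)\le m_j\le j/(2q)$, and $U_{n_{t+1}}\ge\Lambda U_{n_{t+2}}$.

**Blocks and tiles.** A cycle in $\Gamma$ other than $0^\infty$ is a concatenation of *blocks* $0^{g-1}1$. An *$r$-tile* is either a block of length $r$, or a block of length $r+1$ followed by one of length $r-1$. The cycles of $Y_r$ are exactly the concatenations of $r$-tiles. The two-block tiles correspond to the letters $1$ of the child $(\tau,r)$. Let $\mu_r$ be the periodic measure of $(0^{r-1}1)^\infty$.

### 6.4 Gentle steps

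**Construction.** Put $\alpha_k=A_{R^k}-A_{R^{k+1}}$ and $b_k=R^k\alpha_k$, so that
$$b_k\le\sum_{R^k<j\le R^{k+1}}j\gamma_j\le Rb_k.$$
Among the $k$ with $n_t<R^k<n_{t+1}$, call $k$ *good* if $b_k\ge b_{k-1}/\kappa$. The sum of all $b_k$ in this range is at least $U_{Rn_t}/(2R)$. Those that are not good contribute at most $U_{n_t}/\kappa$. We can therefore fix $\kappa\ge2$, depending only on $A$, such that
$$\sum_{k\text{ good}}b_k\ge U_{Rn_t}/(4R).\tag{12}$$

The children of $\tau$ are $(\tau,r_k)$ for good $k$, with $r_k=\lfloor R^k/(100q)\rfloor$ and new value $e'=R^k$. Note that $q(r_k-2)\ge R^k/200$, and that $3m_j<r_k$ for $j\le R^{k-1}$. Let $k_1$ be the first good index, and put
$$j_0=R^{k_1-1},\qquad Z=\{0^\infty\}\cup\bigcup_{k\text{ good}}Y_{r_k}.$$

Define three indicator functions for each good $k$:

- $\psi_k$ indicates that a word $10^{g-1}1$ with $|g-r_k|\le1$ starts in the first $r_k-1$ places.
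- $\psi_k^-$ indicates the same with $g=r_k-1$.
- $z_k$ indicates that a $1$ occurs in the first $r_k-1$ places.

The integrals of $\psi_k$ and $\psi_k^-$ are $r_k-1$ times the frequencies of the corresponding blocks. For good $k$ and $R^k<j\le R^{k+1}$, set
$$\phi_j=\zeta\big(-\chi_{11r_k}+\tfrac12\psi_k+\tfrac18z_k\big)-\eta\psi_k^-.$$

Property (I3) is clear. The child $(\tau,r_k)$ has $s'\ge R^{k-1}\ge n_t$, and (I1) follows. On invariant measures of $Y_{r_k}$, every term has constant integral except $\psi_k^-$. So the child has $\pi'=\eta q\alpha_k(r_k-1)$, which is comparable to $\eta b_k$. This gives (I2), because
$$\sum_{s'<j\le e'}(j-s')\gamma_j\le Rb_{k-1}\lesssim b_k\le U_{n_t}\lesssim U_{n_{t+1}}.$$

**The Claim for the fixed point $0^\infty$.** Take $\nu'=\mu_{\bar r}$, so that $\Delta_n\le n/\bar r$. By (12), the terms $z_k$ gain at least $\zeta U_{Rn_t}/(6400R\bar r)$. The other terms lose at most $(\pi+\eta V_s)/\bar r$. By (8)–(10), the total cost is at most $(36\eta V_s+24U_{n_{t+1}})/\bar r$.

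Now $\pi+\eta V_s\lesssim\eta U_{Rn_t}$ and $U_{n_{t+1}}\le U_{Rn_t}/\Lambda$. So the gain exceeds the cost for small $\eta$.

**The Claim for other cycles.** Divide $\nu$ into *pieces*: the maximal runs of $r_k$-tiles for good $k$, and the remaining single blocks, which we call *odd*. A run of $r_k$-tiles has *level* $k$. The level of an odd block is the largest good $k$ for which $r_k$ is at most its length, or $0$ if there is none. The final $1$ of a piece is a *cut*. The level of a cut is the smaller of the levels of the two adjacent pieces.

Form $\nu'$ as follows, weighting cycles by their length.

- Close each run into its own cycle.
- In an odd block of level $k>0$, close the last $r_k$ places into the cycle $0^{r_k-1}1$.
- Assign all remaining places to $0^\infty$.

Let $\omega_k$ be the window function of the cuts of level at most $k$. Let $k^+$ be the next good index after $k$, with $r_{k^+}=\infty$ if there is none. Then
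$$\Delta_n\le\omega_k(n)\qquad(n<r_{k^+}).\tag{13}$$
Indeed, a window containing no cut is unchanged. If its first cut has level greater than $k$, then both before and after the rearrangement it consists of that $1$ and zeros.

Call a cut *$k$-visible* if it is adjacent to a block of length at most $r_k+1$. The word extending $5r_k$ letters to each side of such a cut is not a word of $Z$. Otherwise it would be a word of some $Y_{r_i}$ with $i\le k$. Both adjacent blocks would then lie in $r_i$-tiles, with no cut between them. For the last good $k$ this argument applies to every cut. So (L) holds with the cuts marked, which deals with the layers $j>n_{t+1}$.

For the layers $j\le j_0$, form $\nu^*$ by erasing the $1$s of the odd blocks of level $0$. The measures $\nu^*$ and $\nu'$ have the same frequency of $1$s, and in both the $1$s are at least $r_*=r_{k_1}-1$ apart. So they agree on words of length at most $r_*$. By (11), these layers and the term $\pi$ gain at least $G_*$, which covers their cost.

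It remains to treat $j_0<j\le n_{t+1}$. Fix a good $k$ and put $w_k=\omega_k(r_k-1)$. Let $v_k$ be the proportion of windows of length $r_k-1$ that contain a $k$-visible cut. Let $p_k$ be $r_k-1$ times the frequency of odd blocks of level $k$ and length at least $r_k+2$.

Every cut of level at most $k$ is $k$-visible or adjacent to such a block. Therefore
$$w_k\le v_k+2p_k,\qquad\nu(\chi_{11r_k})\ge v_k,\qquad\nu'(\psi_k)-\nu(\psi_k)\ge p_k-v_k.$$
For the last inequality, the only blocks counted by $\psi_k$ that are lost are odd blocks of length $r_k-1$. These end in $k$-visible cuts at least $r_k-1$ apart.

The integral of $\psi_k^-$ does not increase, and that of $z_k$ changes by at most $w_k$, by (13). So the layers $R^k<j\le R^{k+1}$ gain at least
$$\zeta q\alpha_kw_k/8.\tag{14}$$

Assign each $j\in(j_0,n_{t+1}]$ to the largest good $k$ with $R^{k-1}<j$. Then $3m_j<r_{k^+}$, so (13) and (1) give $\Delta_{3m_j}\lesssim(j/R^k)w_k$. The sum of $j\gamma_j$ over the $j$ assigned to $k$ is $\lesssim b_k$. This is because $b_{k-1}\le\kappa b_k$, while the $b_i$ decrease geometrically from $k$ until the next good index or the end of the range.

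By (8) and (9), the layers assigned to $k$ cost $\lesssim\eta q\alpha_kw_k$. For small $\eta$ this is covered by (14). The Claim follows for gentle steps.

### 6.5 Steep steps

**Construction.** Let $N,\ell$ be as in Lemma 5, and note that $q\le R^2\ell$. Put
$$\lambda=\lceil\ell/q\rceil,\qquad r=\lfloor N/q\rfloor-\lambda-1,\qquad r_*=\lceil r/2\rceil,\qquad j_0=\lfloor N/2\rfloor.$$
The only child is $(\tau,r)$, with $e'=n_{t+1}$, and $Z=Y_r$. The child has $N-s'\le6R^2\ell\le N/100$. Also $\lambda\le r/10$ and $\ell\le\lambda q\lesssim\ell$. Since $NA_{2N}\le V_N\le\ell A_N$, the number $\alpha=A_N-A_{n_{t+1}}$ lies in $[A_N/2,A_N]$.

Let $P$ be the sum of the following three functions of the first $r+\lambda$ letters:

- the indicator of the prefix $0^r$;
- the indicator that $0^r1$ starts in the first $\lambda$ places;
- the number of occurrences of words $10^{g-1}1$ with $g<r$, capped at $2$.

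Thus $0\le P\le4$. On a cycle whose blocks all have length at least $r_*$, a block of length $g\ne r$ contributes $|g-r|+\lambda$ to the sum of $P$. A block of length $r$ contributes $0$.

Form $\nu^*$ by erasing the final $1$ of every block shorter than $r_*$. Let $z$ indicate that $0^{r_*-1}1$ starts in the first $\lfloor r/2\rfloor$ places, so that $\nu(z)=\lfloor r/2\rfloor\rho(\nu^*)$. For $N<j\le n_{t+1}$ set
$$\phi_j=-\eta(P+13c_{r_*})+\xi z,$$
where $\xi$ is defined by
$$\xi q\alpha\lfloor r/2\rfloor=\pi+\eta q\sum_{e<j\le j_0}\gamma_jm_j+13\eta q\alpha r_*.$$
The lifts depend on $(r+\lambda+1)q\le N$ symbols. Since $V_s\lesssim U_{n_t}\lesssim NA_N$, we have $\xi\lesssim\eta$, and (I3) holds.

Write $\rho^*=\rho(\nu^*)$. By the choice of $\xi$,
$$\begin{aligned}-\pi\rho(\nu)+q\sum_{j\le n_{t+1}}\gamma_j\nu(\phi_j)={}&-\pi(\rho(\nu)-\rho^*)-\eta q\sum_{e<j\le j_0}\gamma_j\big(\nu(c_{m_j})-m_j\rho^*\big)\\&-\eta q\alpha\big[\nu(P)+13(\nu(c_{r_*})-r_*\rho^*)\big].\end{aligned}\tag{15}$$
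On measures carried by $Y_r$, only the term with $P$ survives. So the child has $\pi'=2\eta q\alpha(1+\lambda)$, which is comparable to $\eta\ell A_N$. Also
$$V_{s'}\le V_N+(N-s')A_{s'}\lesssim\ell A_N\lesssim U_{n_{t+1}}.$$
This gives (I1) and (I2) for the child.

**The Claim.** Divide $\nu^*$ into maximal runs of $r$-tiles and the remaining *odd* blocks. Form $\nu'$ by closing each run into its own cycle and giving the remaining mass to $\mu_r$. If $\nu^*$ is carried by $Y_r$, this means $\nu'=\nu^*$. If $\nu^*$ is the fixed point $0^\infty$, it means $\nu'=\mu_r$.

Mark the erased places and all places outside the runs. At least one place is marked, since $\nu$ is not carried by $Y_r$. Windows without marked places are unchanged. If the word of $\nu$ extending $5r$ letters to each side of a place is a word of $Y_r$, then all its $1$s survive except possibly the first. That place then lies in a tile of $\nu^*$ and is unmarked. So (L) holds, which deals with the layers $j>n_{t+1}$.

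For $j\le n_{t+1}$ we have $g_j=h_j$. Put $E=\nu^*(P)-\nu'(P)$. This is the sum of $|g-r|+\lambda$ over the odd blocks, divided by the length of the cycle. It equals $1$ if $\nu^*$ is the fixed point.

We have $\nu(P)\ge\nu^*(P)-12\omega_*(r_*)$, because $r+\lambda\le3r_*$. By (11) and (15), the layers $j\le n_{t+1}$ and the term $\pi$ therefore gain at least
$$G_*+\eta q\alpha\big(\omega_*(r_*)+E\big).\tag{16}$$

Put $a=qA_N$. In passing from $\nu$ to $\nu^*$, the layers $j\le j_0$ cost at most $G_*$. The layers $j_0<j\le n_{t+1}$ cost $\lesssim\varepsilon qA_{j_0}\omega_*(r_*)\lesssim\varepsilon a\,\omega_*(r_*)$. In view of (16), it remains to show that $H=\sum_{j\le n_{t+1}}\gamma_jh_j^\tau$ satisfies
$$|\nu^*(H)-\nu'(H)|\lesssim\varepsilon aE.\tag{17}$$

Subtract a constant so that $H(0^\infty)=0$. Let $\Sigma(g)$ be the sum of $H$ over the cycle $0^{g-1}1$. By Lemma 4(b) and (10),
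$$|\Sigma(r)|\le\sum_{n\ge0}\operatorname{var}_nH\le6\varepsilon V_s\lesssim\varepsilon ra.\tag{18}$$
This proves (17) if $\nu^*$ is the fixed point. If $\nu^*$ is carried by $Y_r$ there is nothing to prove, so assume that it has odd blocks.

We have $\operatorname{var}_nH\le\varepsilon qA_{(n-1)q}$. So for $n\ge r_*$,
$$\operatorname{var}_nH\lesssim\varepsilon a,\qquad\sum_{i\ge n}\operatorname{var}_iH\le\varepsilon V_{(n-2)q}\lesssim\varepsilon a\big((r-n)_++\lambda\big).\tag{19}$$

First close every run and every odd block into its own cycle. Suppose such a piece starts with a block of length $g$ and was followed by a block of length $g'$. Closing it changes its sum by at most $\sum_{i\ge\min(g,g')}\operatorname{var}_iH$. Blocks in runs have length at least $r-1$, and every run is followed by an odd block. By (19), the total change per unit length is $\lesssim\varepsilon aE$.

Next compare the cycles $0^{g-1}1$ and $0^{r-1}1$ by matching their last $\min(g,r)$ places. The matched places share at least $\min(g,r),\min(g,r)+1,\dots$ letters. Each of the other $|g-r|$ places begins with at least $r_*$ zeros. By (19), $|\Sigma(g)-\Sigma(r)|\lesssim\varepsilon a(|g-r|+\lambda)$. Together with (18), this gives
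$$|\Sigma(g)-g\,\mu_r(H)|\lesssim\varepsilon a(|g-r|+\lambda).$$
Summing over the odd blocks proves (17). This completes the proof of the Claim and of Theorem A. ∎

## 7. Proof of Corollary C

(1) Suppose that $(*)$ fails. In both cases of Lemma 5 we have $n_{t+1}U_{n_{t+1}}\gtrsim n_tU_{n_t}$. In the steep case this follows from $n_{t+1}U_{n_{t+1}}\gtrsim\ell NA_N$. Since $n_t\ge R^t$, there are $c,k>0$ with $U_{n_t}\ge cn_t^{-k}$ for all $t$. This is impossible if $A$ decays faster than every power.

(2) If the limit is $0$, then $A$ decays faster than every power and (1) applies. Otherwise Theorem B applies.

(3) Choose $N_k$ with $N_{k+1}\ge4N_k$ and $\sum_{j\ge N_k}B_j\le1/(2k+2)!$. Put
$$A_j=B_j+\sum_{k\ge1}\frac1{N_k}\Big(\frac{1_{\{j<2N_k\}}}{(2k)!}+\frac{1_{\{j<4N_k\}}}{(2k+1)!}\Big).$$
Take $L=N_k$ and $m=3N_k$. Then $V_m\ge1/(2k+1)!$ and $V_{m+L}=O(1/(2k+2)!)$. Also $V_L\ge1/(2k)!$ and $mA_m\le3V_{2N_k}=O(1/(2k+1)!)$. Both quotients in $(*)$ are therefore $O(1/k)$. ∎
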